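# Metric TSP within 3/2 − 10⁻⁶ of the subtour LP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm for general metric TSP that finds a tour of cost at most $3/2-10^{-6}$ times the value of the subtour LP. The best published bound on both the approximation ratio and the integrality gap is about $3/2-10^{-34}$. Our proof uses neither the polygon structure of near-minimum cuts nor real stable polynomials. Its main new step couples two spanning trees by matroid intersection and extracts fifteen tours from them by linear algebra over $\mathbb F_2$. This step alone gives the ratio $22/15$ on all cycle cut instances, half-integral or not.

## 1. Introduction

In metric TSP we are given $n\ge3$ cities with a metric $c$, and we seek a cheapest Hamiltonian cycle. The *subtour polytope* consists of the vectors $x\ge 0$ with $x(\delta(v))=2$ for every city $v$ and $x(\delta(S))\ge2$ for every nonempty proper set $S$ of cities. The subtour LP minimizes $c(x)=\sum_e c_ex_e$ over this polytope. Its integrality gap is conjectured to be $4/3$.

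### Previous results

Christofides [Chr] and Serdyukov [Ser] gave a $3/2$-approximation. Wolsey [Wol] and Shmoys and Williamson [SW] showed that it also bounds the integrality gap.

Karlin, Klein and Oveis Gharan improved the ratio to $3/2-\varepsilon$ with $\varepsilon>10^{-36}$ [KKO21]. They then extended this to the integrality gap [KKO22] and derandomized it [KKO23]. Gurvits, Klein and Leake [GKL] raised $\varepsilon$ to about $10^{-34}$. A 2026 preprint of Song [Song], cited in [LLL+], sharpens the constant again. I have not been able to consult it; to my knowledge its $\varepsilon$ is of order $10^{-30}$.

Better bounds are known in special cases: $1.49776$ for half-integral $x$ [KT], and $89/64$ for graphic metrics [GST]. Call $S$ *tight* if $x(\delta(S))=2$. Call $x$ a *cycle cut point* if every tight set with at least two cities is the union of two smaller tight sets. Jin, Klein and Williamson [JKW] proved the ratio $4/3$ for half-integral cycle cut points and asked about cycle cut points that are not half-integral.

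### New results

**Theorem 1.** *There is a deterministic polynomial-time algorithm that, given a metric $c$ and a rational point $x$ of the subtour polytope, finds a Hamiltonian cycle of cost at most $(3/2-10^{-6})\,c(x)$. In particular, the integrality gap of the subtour LP is at most $1.499999$.*

**Theorem 2.** *If $x$ is any cycle cut point, a Hamiltonian cycle of cost at most $\frac{22}{15}c(x)$ can be found in polynomial time.*

By known reductions, Theorem 1 gives the ratio $3/2-10^{-6}$ for the 2-edge-connected spanning multi-subgraph problem [GB], and every larger ratio for path TSP [TVZ]. The $4/3$ conjecture remains open, and we do not improve the half-integral or graphic bounds.

### Approach and credits

If a minimum spanning tree is noticeably cheaper than $c(x)$, the Christofides–Serdyukov algorithm suffices. Otherwise the components formed by Kruskal's algorithm are nearly tight on average, and we build three more tours from this hierarchy of components.

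- The first tour (Sections 3 and 4) is cheap if most merges in the hierarchy join two sets with $x$-mass close to 1 between them. As in [JKW], we seek odd parity on pairs of edges. These pairs resemble the removable pairs of Mömke and Svensson [MS], but their edges need not share an endpoint. We control the parities by adapting Jaeger's proof of the 8-flow theorem [Jae].
- The other two tours (Sections 5 and 6) cover the remaining case. They omit tree edges that parity correction is likely to replace. Deleting edges and reconnecting them after parity correction is an idea of Sebő and van Zuylen [SvZ]; see also [GST]. Section 6 also uses the standard device, prominent in [KKO21], of conditioning a maximum-entropy tree to be connected inside a nearly tight set.

## 2. Preliminaries

Distinct cities have positive distance. (Duplicate cities can be deleted without increasing the LP optimum [SW].) Scale the costs so that $c(x)=1$. Write $a^+=\max(a,0)$.

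Replace one city $v_0$ by two copies $v',v''$. Each gets a copy of every edge at $v_0$, with the same cost and half the $x$-value. Let $V$ be the resulting vertex set and $E$ the support of $x$. Add a root $r\notin V$ and two *root edges* $rv',rv''$ of cost 0 and value 1. Cuts $\delta(S)$ include root edges, but $E$ does not. We write $E(S)$ for the edges inside $S$, and $E(A,K)$ for those between $A$ and $K$.

For nonempty $S\subseteq V$, define the *excess*
$$\operatorname{ex}(S)=x(\delta(S))-2\ge0 .$$
It vanishes on singletons and on $V$. Since $x(E(S))=|S|-1-\operatorname{ex}(S)/2$, the restriction of $x$ to $E$ lies in the spanning tree polytope of $(V,E)$. Every random spanning tree $T$ with marginals $x$ satisfies
$$\mathbb E[\text{number of components of }T[S]]=1+\operatorname{ex}(S)/2. \tag{1}$$

A *tour* is a multiset of edges that has all degrees even and connects $V$. Identifying $r,v',v''$ and shortcutting turns a tour into a Hamiltonian cycle of no greater cost.

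We use three classical theorems, all with polynomial-time algorithms [Sch].

- **Matroid intersection** [E70]. A point in the base polytopes of two matroids is a convex combination of polynomially many common bases.
- **Matroid covering** [E65]. If $|X|\le k\operatorname{rank}(X)$ for every subset $X$ of a matroid, its ground set can be partitioned into $k$ independent sets.
- **Joins** [EJ]. For any nonnegative costs $c'$ and any edge multiset $F$, there is an edge set $J$ such that $F+J$ has all degrees even and $c'(J)\le c'(x)/2$.

A *request* is a pair $(A,K)$ of disjoint subsets of $V$ with $E(A,K)\ne\emptyset$. Its *price* is
$$\gamma\cdot x\big(\delta(A)\setminus E(A,K)\big),\qquad\text{where }\gamma=\min_{e\in E(A,K)}c_e .$$

**Lemma 3.** *Let $F$ be an edge multiset, and let $(A_i,K_i)$ be requests with every $|F\cap\delta(A_i)|$ odd. Suppose that $F$ connects $V$ whenever one arbitrary edge from each $E(A_i,K_i)$ is added. Then we can find a tour of cost at most $c(F)+\frac12$ plus the sum of the prices.*

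*Proof.* Define $c'$ by adding, for each $i$, a surcharge $2\gamma_i$ to every edge of $\delta(A_i)\setminus E(A_i,K_i)$. Take a join $J$ for $F$ with $c'(J)\le c'(x)/2$. The right side equals $\frac12$ plus the sum of the prices.

By parity, $J$ meets each $\delta(A_i)$. If $J$ misses $E(A_i,K_i)$, it therefore contains an edge carrying the $i$th surcharge. This surcharge pays for adding two copies of the cheapest edge of $E(A_i,K_i)$. After these additions, $F+J$ is a tour. ∎

## 3. Fifteen tours from two trees

A *hierarchy* is a laminar family on $V$ that contains $V$ and all singletons. Its non-singleton members are *clusters*. The *children* of a cluster are its maximal proper subsets in the family.

Fix a hierarchy, and order $V$ so that every cluster is an interval. Given spanning trees $T_1,T_2$ of $(V,E)$, let $H$ be their disjoint union. Orient each edge of $T_1$ towards its earlier end, each edge of $T_2$ towards its later end, and the root edges towards $r$. Call $(T_1,T_2)$ *balanced* if every vertex of $V$ then has out-degree exactly 2.

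**Lemma 4.** *There is a distribution on polynomially many balanced pairs in which both trees have marginals $x$.*

*Proof.* Take two copies of $E$, oriented as above. One matroid is the direct sum of the two graphic matroids. The other is the partition matroid that allows two arcs out of each vertex, except that it allows only one out of each of $v'$ and $v''$. Every edge at a vertex leaves that vertex in exactly one of the two copies. Hence $(x,x)$ lies in both base polytopes, and matroid intersection applies. ∎

A *bundle system* for a balanced pair is specified as follows. For each cluster, choose a spanning tree on its children. For each edge $uv$ of this tree, choose a *bundle* of one of two kinds:

- a *pair*: one edge of $T_1$ and one edge of $T_2$, both joining the children $u$ and $v$;
- a *single*: one edge joining $u$ and $v$, which is either an edge of $H$ or a *new* copy of an edge of $E$.

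Edges of $H$ in no bundle are *spare*. Choosing one edge from each bundle always gives a spanning tree of $V$ that is connected inside every cluster.

**Proposition 5.** *Given a balanced pair and a bundle system, we can find a tour of cost at most*
$$\tfrac{11}{15}\,c(\text{pairs})+\tfrac{22}{15}\,c(\text{singles})+\tfrac{8}{15}\,c(\text{spare edges}).$$

*Proof.* Let $H^+$ consist of $H$, the new edges and the root edges. Let $Z$ be its cycle space over $\mathbb F_2$, that is, the space of edge sets with all degrees even. Each bundle $b$ defines a linear form $\sigma_b(F)=|F\cap b|\bmod 2$ on $Z$.

**Step 1: every $\sigma_b$ is nonzero.** The orthogonal complement of $Z$ is the space of cuts. So if $\sigma_b=0$, then $b=\delta_{H^+}(S)$ for some nonempty $S\subseteq V$.

Exactly $2|S|$ arcs have their tail in $S$. At most $2(|S|-1)$ arcs lie inside $S$, because $T_1$ and $T_2$ are trees. Thus at least two arcs leave $S$. It follows that $b$ is a pair and both its arcs leave $S$.

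Let $b$ join the children $u$ and $v$. These are disjoint intervals, so one arc goes from $u$ to $v$ and the other from $v$ to $u$. Hence $S$ meets both $u$ and $v$. Each of $u,v$ is connected in $H^+-b$, so $S$ contains both. Then neither arc leaves $S$, a contradiction.

**Step 2: a set $X$ of distinct forms $\sigma_b$ of rank $d$ has at most $4d$ elements.** Choose one bundle to represent each form in $X$. Let $T_0$ be a spanning tree of $H^+$ consisting of one edge from every bundle of the system and one root edge.

The fundamental cycles of $T_0$ span $Z$. So we can choose $d$ of them on which $X$ still has rank $d$. Let $H'$ be $T_0$ together with the corresponding $d$ non-tree edges. The forms in $X$ remain distinct and nonzero on the cycle space of $H'$.

At most $d$ of the representing bundles contain one of these $d$ edges. Each of the others meets $H'$ in exactly one edge; let $Y$ be the set of those edges. Their coordinate forms are distinct and nonzero, so no cut of $H'$ consists of one or two edges of $Y$.

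Contract all edges of $H'$ outside $Y$. The resulting connected graph has edge set $Y$, cycle rank at most $d$, and no cut of size one or two. If it has one vertex, then $|Y|\le d$. Otherwise it has at most $2|Y|/3$ vertices, so $d\ge|Y|/3$. In both cases $|X|\le d+|Y|\le4d$.

**Step 3: averaging.** By matroid covering, the distinct forms split into four independent sets. For the $j$th set, solve a linear system to find $F_j\in Z$ on which all its forms equal 1. Let
$$F=a_1F_1+a_2F_2+a_3F_3+a_4F_4,\qquad a\text{ uniform in }\mathbb F_2^4\setminus\{0\}.$$
For every bundle that $F$ misses, add two copies of its cheapest edge. The result is a tour.

Membership of an edge in $F$ is a linear function of $a$, and each $\sigma_b(F)$ is a nonzero linear function of $a$. A nonzero linear function equals 1 with probability $8/15$. The expected costs are therefore as follows.

- A spare edge $e$ costs at most $\frac8{15}c_e$.
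- A single $e$ costs $(\frac8{15}+2\cdot\frac7{15})c_e=\frac{22}{15}c_e$.
- In a pair $\{e,f\}$, the two membership functions are different. If both are nonzero, they vanish together with probability $3/15$, and the cost is $\frac8{15}(c_e+c_f)+\frac6{15}\min(c_e,c_f)$. If, say, that of $e$ is zero, the cost is $\frac8{15}c_f+\frac{14}{15}\min(c_e,c_f)$. Both expressions are at most $\frac{11}{15}(c_e+c_f)$.

Return the best of the fifteen tours. ∎

**Proof of Theorem 2.** Suppose a tight set $S$ of cities is the union of smaller tight sets $A$ and $B$. The inequality
$$x(\delta(A\setminus B))+x(\delta(B\setminus A))\le x(\delta(A))+x(\delta(B))=4$$
shows that $B\setminus A$ is tight. So $S$ is a disjoint union of two tight sets, and a minimum cut of $x$ restricted to $S$ finds such a partition.

Split the set $V\setminus\{v',v''\}$ recursively in this way. Then add the tight sets $\{v'\}$, $\{v''\}$, $V\setminus\{v''\}$ and $V$. This gives a hierarchy of tight sets in which every cluster has two children.

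By (1), each tree from Lemma 4 has exactly one edge between the two children of each cluster. Thus all of $H$ splits into pairs. Since $\mathbb E\,c(H)=2$, Proposition 5 gives a tour of cost at most $22/15$. ∎

## 4. The hierarchy of a general instance

Fix
$$\xi=0.003,\qquad \eta=0.009.$$
Let $1-\Gamma$ be the cost of a minimum spanning tree of $(V,E)$, so that $\Gamma\ge 0$.

For $\theta>0$, let $\mathcal K(\theta)$ be the set of components of $(V,\{e\in E:c_e\le\theta\})$. Take thresholds $\theta_j=\theta_0(1+\xi)^j$ for $j\in\mathbb Z$, where $\theta_0$ will be chosen in Lemma 6. From now on the hierarchy is $\bigcup_j\mathcal K(\theta_j)$.

For a cluster $P$ that first appears in $\mathcal K(\theta_{j+1})$, we use the following notation.

- Put $h_P=\theta_j$. The number of children of $P$ is $n_P+1$.
- $E_P$ is the set of edges between different children. They all cost more than $h_P$. Those of cost at most $(1+\xi)h_P$ are *light*, and $\ell_P$ is the total $x$-value of the others.
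- For children $u,v$, let $x_{uv}$ be the total value of the light edges between them. The simple graph $L_P$ on the children has an edge $uv$ whenever $x_{uv}>0$. It is connected.
- For a child $w$, put $t_w=x(\delta(w)\cap\delta(P))$. The two children with largest $t_w$ are the *end children*, with ties broken arbitrarily. Let $\tau_P$ be the sum of $t_w$ over all other children.

Define also
$$\alpha_P=\sum_{w\text{ child of }P}\operatorname{ex}(w),\qquad \beta_P=\operatorname{ex}(P)+2\ell_P,\qquad \Phi_P=n_P-\sum_{uv\in E(L_P)}(2x_{uv}-1)^+ .$$
The quantity $\Phi_P$ vanishes when $L_P$ is a path with all $x_{uv}=1$, as in a cycle cut. Summing $x(\delta(w))$ over the children gives
$$x(E_P)=n_P+\tfrac12\big(\alpha_P-\operatorname{ex}(P)\big). \tag{2}$$
For any quantity $f$ indexed by clusters, write $\langle f\rangle=\sum_Ph_Pf_P$.

**Lemma 6.** *We have $\langle n\rangle\le1$ and $(1+\xi)\langle\operatorname{ex}\rangle\le\langle\alpha\rangle$. Moreover, we can choose $\theta_0$ so that*
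$$\langle\alpha\rangle,\ \langle\beta\rangle\le\frac{2\Gamma}{\ln(1+\xi)}.$$

*Proof.* A minimum spanning tree has $n_P$ edges in each $E_P$, which gives the first claim. Every cluster $P\ne V$ is a child of a cluster $Q$ with $h_Q\ge(1+\xi)h_P$, and $\operatorname{ex}(V)=0$. This gives the second.

Put $s(\theta)=x(\{e\in E:c_e>\theta\})-(|\mathcal K(\theta)|-1)$. Then $\int_0^\infty s(\theta)\,d\theta=\Gamma$. Summing the cuts of the components gives
$$s(\theta)=\sum_{K\in\mathcal K(\theta)}\Big(\tfrac12\operatorname{ex}(K)+x(\{e\in E(K):c_e>\theta\})\Big).$$
So the clusters with $h_P=\theta_j$ satisfy $\sum\alpha_P\le2s(\theta_j)$ and $\sum\beta_P\le2s(\theta_{j+1})$. Both $\langle\alpha\rangle$ and $\langle\beta\rangle$ are therefore at most $2\sum_j\theta_js(\theta_j)$.

If $\theta_0=(1+\xi)^u$ with $u$ uniform in $[0,1)$, the sum $\sum_j\theta_js(\theta_j)$ has mean $\Gamma/\ln(1+\xi)$. The function $s$ is a nonnegative right-continuous step function that jumps only at edge costs. Hence the sum is minimized when some threshold equals an edge cost. It suffices to try $\theta_0=c_e$ for each $e\in E$. ∎

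**Lemma 7.** *Let $T$ be a random spanning tree with marginals $x$, and let $R$ be a set of children of $P$. Among the light edges of $T$ between members of $R$, keep a maximal subset that forms a forest on $R$.*

1. *The expected number of discarded edges is at most $\frac12\sum_{w\in R}\operatorname{ex}(w)$.*
2. *If $R$ contains all children, the expected number of components of the forest is at most $1+\beta_P/2$.*

*Proof.* The edges in question form a forest on the components of the graphs $T[w]$, $w\in R$. Each identification of two such components raises the cycle rank by at most one. So (1) gives part 1.

In part 2, the number of components is at most that of $T[P]$ plus the number of non-light edges in $T\cap E_P$. Its expectation is at most $1+\operatorname{ex}(P)/2+\ell_P$. ∎

**Proposition A.** *We can find a tour of cost at most*
$$\frac{22}{15}+\frac{8+11\xi}{15}\,\Big\langle\Phi+\alpha+\frac\beta2\Big\rangle .$$

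*Proof.* Draw $(T_1,T_2)$ from Lemma 4. In each cluster $P$, apply Lemma 7 with all children to get forests $R_1\subseteq T_1$ and $R_2\subseteq T_2$. Pair an edge of $R_1$ with an edge of $R_2$ whenever they join the same two children. Make the other edges of $R_1$ singles, and complete $R_1$ to a spanning tree on the children using new light singles.

Let $a_P$ be the number of singles in $P$, of which $b_P$ are new. By Lemma 7, $\mathbb E\,b_P\le\beta_P/2$, and the expected number of pairs is at least
$$\sum_{uv:\,x_{uv}>1/2}\big(\Pr[R_1\text{ has an edge }uv]+\Pr[R_2\text{ has an edge }uv]-1\big)\ \ge\ \sum_{uv}(2x_{uv}-1)^+-\alpha_P .$$
Thus $\mathbb E\,a_P\le\Phi_P+\alpha_P$.

There are $|H\cap E_P|-2n_P+a_P+b_P$ spare edges in $E_P$, each of cost at least $h_P$. Compare the bound of Proposition 5 with $\frac{11}{15}c(H)$. A single from $H$ adds $\frac{11}{15}$ of its cost, a new single adds $\frac{22}{15}$ of its cost, and a spare edge subtracts $\frac3{15}$ of its cost. So the tour costs at most
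$$\frac{11}{15}c(H)+\frac{8+11\xi}{15}\langle a+b\rangle-\frac3{15}\sum_Ph_P\big(|H\cap E_P|-2n_P\big).$$
By (2), the last sum has expectation $\langle\alpha-\operatorname{ex}\rangle$, which is nonnegative by Lemma 6. Also $\mathbb E\,c(H)=2$. Trying every balanced pair in the distribution gives the claim. ∎

The next two sections show that either $\langle\Phi\rangle$ is small or another cheap tour exists.

## 5. Savings inside a cluster

Run the following procedure in each cluster $P$. Maintain a set $R$ of children, initially all of them. For $w\in R$, put
$$\rho(w)=x(\delta(w))-\sum_{v\in R\setminus\{w\}}x_{wv}\ \ge 0 .$$
A *move* consists of two adjacent vertices $w,u$ of $L_P[R]$ such that:

1. $w$ is neither an end child nor a cut vertex of $L_P[R]$;
2. $w$ has a neighbor in $R$ other than $u$, and all such neighbors lie in one component $K$ of $L_P[R\setminus\{u,w\}]$;
3. the *gain* $g=1-\rho(w)-x_{uw}$ is at least $\eta$.

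While a move exists, perform it by deleting $u$ and $w$ from $R$. Let $m_P$ be the number of moves and $g_P$ their total gain. Then $m_P\le g_P/\eta$.

**Proposition B.** *We can find a tour of cost at most $\frac32+\frac\xi2\langle\alpha\rangle-0.33\,\langle g\rangle$.*

*Proof.* We build $F$ and a list of requests for Lemma 3. Handle the clusters from largest to smallest, and the moves of each cluster in order.

Consider a move $(w,u)$ in a component $C$ of the current graph $L_P[R]$. Since $C-w$ is connected, $u$ is adjacent to every component of $C-u-w$.

- Add a light edge from $u$ to each of these components other than $K$.
- Add a light edge either from $u$ to $w$ or from $u$ to $K$, whichever makes $|F\cap\delta(w)|$ odd.
- Make the request $(w,\bigcup K)$.

No edge added later belongs to $\delta(w)$, so its parity is final. After the last move in $P$, add a cheapest light spanning tree on each component of the final graph $L_P[R]$.

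Undoing the moves in reverse order shows that the edges added for $P$, with any one edge for each request, form a spanning tree on its children. So Lemma 3 applies, and exactly $n_P-m_P$ edges were added for $P$.

We now bound their cost. Write $h=h_P$ and $\theta=(1+\xi)h$. Each light edge has a discount $d_e=\theta-c_e\in[0,\xi h]$. For a set $Y$ of light edges, put $D(Y)=\sum_{e\in Y}x_ed_e$. The light edges of $E_P$ are partitioned into groups $Y$ of three kinds.

*Edges within the final $R$.* We may form the final trees by extending the forest of Lemma 7. Hence the cheapest such trees cost at most $\theta$ per edge, plus
$$-D(Y)+\tfrac12\xi h\sum_{v\in R}\operatorname{ex}(v).$$

*Edges from $w$ to $K$ in a move.* Their total value is $\mu=1+g+\operatorname{ex}(w)$, so the cheapest costs at most $\theta-D(Y)/\mu$. The price of the request is at most
$$(1-g)\big(\theta-D(Y)/\mu\big)\le(1-g)\theta-D(Y)+\xi h\big(2g+\operatorname{ex}(w)\big).$$

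*Edges from $u$ to the rest of the current $R$ in a move.* These satisfy
$$0\le-D(Y)+\xi h\big(2+\operatorname{ex}(u)\big).$$

Add these bounds, and charge $\theta$ for every edge added during a move. The edges and requests for $P$ cost at most
$$\theta(n_P-g_P)-D(\text{light edges})+\xi h(\alpha_P+2m_P+2g_P).$$
On the other hand, $\sum_{e\in E_P}c_ex_e\ge\theta\,x(E_P)-D(\text{light edges})$. Use (2) and sum over $P$. The total cost of $F$ and all requests is at most
$$1-\tfrac{1+\xi}2\langle\alpha-\operatorname{ex}\rangle+\xi\langle\alpha\rangle+2\xi\langle m\rangle-(1-\xi)\langle g\rangle .$$
Lemma 6 gives $(1+\xi)\langle\alpha-\operatorname{ex}\rangle\ge\xi\langle\alpha\rangle$. Also $1-\xi-2\xi/\eta>0.33$. Lemma 3 completes the proof. ∎

The next lemma bounds $\Phi_P$ using the fact that no move remains.

**Lemma 8.** *Every cluster satisfies*
$$\Phi_P\le3\eta n_P+4\tau_P+12m_P+10g_P+5\alpha_P+\operatorname{ex}(P)+10\ell_P .$$

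*Proof.* We drop the subscript $P$. Let $R$ be the final set, which is nonempty, and let $\kappa\ge1$ be the number of components of $L[R]$. For a set $W$ of children, write $\alpha(W)=\sum_{w\in W}\operatorname{ex}(w)$. For $W\subseteq R$, write $\rho(W)=\sum_{w\in W}\rho(w)$. Let $R^\circ$ be $R$ without the end children, and put
$$\Delta=2m+2g+\alpha-\alpha(R).$$

**Step 1: outside mass.** We claim that
$$\rho(R)\le2+\operatorname{ex}(P)+2\ell+\Delta,\qquad \rho(R^\circ)\le\tau+2\ell+\Delta. \tag{3}$$
Before any move, these hold with $\Delta=0$. In a move of gain $g'$, deleting $u$ raises either sum by at most $2+\operatorname{ex}(u)$. At that point $\rho(w)=1-g'$. Deleting $w$ removes this term from both sums and adds at most $1+g'+\operatorname{ex}(w)$. The total increase is at most $2+2g'+\operatorname{ex}(u)+\operatorname{ex}(w)$, which proves (3).

**Step 2: reduction to blocks.** A *block* of $L[R]$ is a bridge or a maximal 2-connected subgraph. For a block $B$ with $|B|$ vertices, put
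$$\phi(B)=|B|-1-\sum_{uv\in E(B)}(2x_{uv}-1)^+ .$$
Since $n=2m+\kappa-1+\sum_B(|B|-1)$, we have
$$\Phi\le2m+\kappa-1+\sum_B\phi(B). \tag{4}$$

Deleting all $b$ bridges leaves $\kappa+b$ components. The union of the children in each component has cut value at least 2. Hence $\rho(R)+2\sum_{\text{bridges}}x_{uv}\ge2(\kappa+b)$, and
$$\sum_{\text{bridges}}\phi(B)\le\sum_{\text{bridges}}2(1-x_{uv})\le\rho(R)-2\kappa. \tag{5}$$

Set $\phi'(B)=0$ for bridges and $\phi'(B)=\phi(B)$ for the other blocks.

**Step 3: one block.** Call a vertex of $R$ *special* if it is a cut vertex or an end child, and *ordinary* otherwise. Suppose $B$ has $k_B$ special vertices, and let $W$ be its set of ordinary vertices. Define
$$\operatorname{err}(B)=\begin{cases}\min(\operatorname{ex}(z),2)&\text{if }k_B=1\text{, with special vertex }z,\\ \alpha(W)/2&\text{if }k_B=2,\\ 0&\text{otherwise.}\end{cases}$$
We claim that
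$$\phi'(B)\le3\eta(|B|-1)+4\rho(W)+2(k_B-2)+\operatorname{err}(B). \tag{6}$$

First we show
$$2\rho(W)+2(k_B-2)+\operatorname{err}(B)\ge0. \tag{7}$$
This is clear for $k_B\ge2$. If $k_B=0$, then $B$ is a whole component, so $\rho(W)\ge2$. If $k_B=1$, let $y=\sum_{w\in W}x_{wz}$. The cuts around $W$ and around $W\cup\{z\}$ give
$$\rho(W)+y\ge2,\qquad\rho(W)+2+\operatorname{ex}(z)-y\ge2 .$$
So $2\rho(W)\ge(2-\operatorname{ex}(z))^+$, which is (7). In particular, (6) holds for bridges.

Now let $|B|\ge3$, and put $a_w=\eta+\rho(w)$ for $w\in W$. Such a $w$ has at least two neighbors in $R$. They all lie in $B$ and are connected in $B-w$. Take a minimal tree in $B-w$ that contains them. It has at least two leaves, and each leaf $u$ is a neighbor for which $(w,u)$ satisfies conditions 1 and 2 of a move. Since no move remains, $x_{uw}>1-a_w$.

Thus each $w\in W$ can *pick* two incident edges of $B$ of value greater than $1-a_w$. For each pick, count half of the term $(2x_{uw}-1)^+$. No edge is picked more than twice, so
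$$\phi(B)\le k_B-1+2\sum_{w\in W}a_w. \tag{8}$$
We have $2|W|\le3(|B|-1)$. For $k_B\le1$, (6) now follows from (7) and (8). For $k_B\ge3$, it follows from (8) and $k_B-1\le2(k_B-2)$.

Suppose $k_B=2$, so $W\ne\emptyset$. The number of edges picked exactly once is even.

- If this number is positive, the uncounted halves of two such edges improve (8) by at least $1-2\max_wa_w$. Hence
$$\phi(B)\le2\sum_wa_w+2\max_wa_w\le2\eta(|B|-1)+4\rho(W).$$
- If it is zero, every picked edge has both ends in $W$. The cut around $W$ then gives $2\le\alpha(W)+2\sum_wa_w$. So (8) yields $\phi(B)\le3\sum_wa_w+\alpha(W)/2$.

This proves (6) in every case.

**Step 4: summation.** Consider a component of $L[R]$ with at least one edge. Let $b_z\ge2$ be the number of blocks containing the cut vertex $z$. The component has $1+\sum_z(b_z-1)$ blocks, and at most two of its special vertices are not cut vertices. Therefore
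$$\sum_B(k_B-2)\le-\sum_z(b_z-2).$$
A cut vertex $z$ contributes at most $2\operatorname{ex}(z)+2(b_z-2)$ to $\sum_B\operatorname{err}(B)$. Any other vertex contributes at most its excess. Summing (6) over all blocks of all components gives
$$\sum_B\phi'(B)\le3\eta n+4\rho(R^\circ)+2\alpha(R).$$
Combine this with (3), (4), (5) and $\kappa\ge1$ to get
$$\Phi\le3\eta n+4\tau+2m+5\Delta+2\alpha(R)+\operatorname{ex}(P)+10\ell .$$
Substituting the definition of $\Delta$ proves the lemma. ∎

## 6. Savings at the boundary of a cluster

It remains to handle $\tau$. Let $\mu$ be the maximum-entropy distribution on spanning trees of $(V,E)$ with marginals $x$. For weights $\lambda\ge0$, let $\mu_\lambda(T)$ be proportional to $\prod_{e\in T}\lambda_e$. We use two known facts.

**Approximation** ([AGM+, SV]; see [KKO21] and the explicit statement in [LLL+, §4.2]). For every fixed $\zeta>0$, one can compute weights $\lambda$ in deterministic polynomial time such that $\mu_\lambda$ has marginals at most $(1+\zeta)x$ and total variation distance at most $\zeta$ from $\mu$.

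**Conditioning.** Suppose that $T[P]$ is connected with positive probability under $\mu$, and condition on this event. Then:

- (a) $T\cap E(P)$ and $T\setminus E(P)$ are independent;
- (b) marginals in $E(P)$ do not decrease, and all other marginals do not increase;
- (c) any two distinct edges are nonpositively correlated.

Indeed, under $\mu_\lambda$ the conditioned tree consists of independent weighted random spanning trees of the graph induced on $P$ and of the graph with $P$ contracted. Statements (b) and (c) follow from Kirchhoff's formula and Rayleigh monotonicity [LP, Ch. 4]. All three statements pass to the limit $\mu$.

**Proposition C.** *We can find a tour of cost at most*
$$\frac32+2\cdot10^{-9}-\frac1{1200}\Big\langle\tau-0.0013\,n-\alpha-\frac{19}6\operatorname{ex}\Big\rangle .$$

*Proof.* For a spanning tree $T$, let $T^+$ be $T$ together with the root edges. For a cluster $P$ and a child $w$, put
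$$I_w=|T\cap\delta(w)\cap E_P|,\qquad O_w=|T^+\cap\delta(w)\cap\delta(P)|,\qquad N_P=|T^+\cap\delta(P)|\ge1 .$$
Call $w$ *ready* if $t_w\le0.8$, $T[P]$ is connected, and $I_w=O_w=1$. Define
$$U_P=\frac1{N_P}\sum_{w\text{ ready}}(1-t_w).$$
At most $N_P$ children are ready, so $0\le U_P\le1$.

**Step 1: every $T$ gives a tour of cost at most $c(T)+\frac12-\frac12\langle U\rangle$.** In each cluster $P$ with a ready child, choose a ready child $w_P$ with $1-t_{w_P}\ge U_P$. Let $e_P$ and $f_P$ be the edges counted by $I_{w_P}$ and $O_{w_P}$, respectively.

Say that $P$ conflicts with $Q$ if $f_P=e_Q$. For each $P$ there is at most one such $Q$, and it strictly contains $P$. So the conflicts form a forest. Two-color this forest, and select the color class with the larger total $\sum h_PU_P$.

Let $F$ be $T^+$ without the edges $e_P$ of the selected clusters. For each selected $P$, make the request $(w_P,P\setminus w_P)$. Then $F\cap\delta(w_P)=\{f_P\}$, which has odd size.

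We check the connectivity condition of Lemma 3. Both $T[w_P]$ and $T[P\setminus w_P]$ are connected, and any edge deleted inside them belongs to a smaller cluster. By induction from small clusters to large, adding one edge per request reconnects the ends of every deleted edge.

Each deleted edge costs more than the price of its request by at least $c(e_P)(1-t_{w_P})\ge h_PU_P$. Lemma 3 gives the stated bound.

**Step 2: for $T\sim\mu$,**
$$\mathbb E\,U_P\ge\frac1{600}\Big(\tau_P-0.0013\,n_P-\alpha_P-\frac{19}6\operatorname{ex}(P)\Big). \tag{9}$$
Write $q=\operatorname{ex}(P)$, so that $\sum_wt_w=2+q$. If $q\ge1$, then $\tau_P\le3q$. If a non-end child has $t_w>0.8$, then so do both end children, which gives $q>0.4$ and $\tau_P<q+0.4<2q$. In these cases (9) is trivial, so assume neither occurs.

By (1), $T[P]$ is connected with probability at least $1-q/2$. Condition on this event. The marginals in $E(P)$ rise by a total of $q/2$, and the other marginals fall by the same total. Let $b_w$ be the rise in $\mathbb E I_w$ and $a_w$ the fall in $\mathbb E O_w$. By (b), these numbers are nonnegative, with
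$$\sum_wb_w\le q,\qquad\sum_wa_w\le q/2.$$

Fix a non-end child $w$. Write $t=t_w$, $t'=t-a_w$ and $v=t-\operatorname{ex}(w)-a_w-b_w$, and suppose first that $v>0$. Since $I_w\ge1$,
$$\Pr[I_w=1]\ge2-\mathbb E I_w=t-\operatorname{ex}(w)-b_w .$$
By (c),
$$\Pr[O_w=1]\ge\mathbb E O_w-\mathbb E[O_w(O_w-1)]\ge t'(1-t'),$$
$$\mathbb E[\mathbf 1_{O_w=1}N_P]\le\mathbb E[O_w(1+N_P-O_w)]\le t'(3+q).$$
The Cauchy–Schwarz inequality now gives
$$\mathbb E[\mathbf 1_{O_w=1}/N_P]\ge \frac{t'(1-t)^2}{3+q}.$$
We also have $(t-\operatorname{ex}(w)-b_w)\,t'\ge vt$. By (a), the conditional expected contribution of $w$ to $U_P$ is therefore at least $vt(1-t)^3/(3+q)$.

For $0<v\le t\le0.8$ we have
$$vt(1-t)^3\ge(v-0.0013)/200 .$$
Indeed, if $t\ge0.0051$, then $t(1-t)^3\ge1/200$. Otherwise the left side is at least $0.98v^2$, and the quadratic $0.98v^2-(v-0.0013)/200$ has negative discriminant.

So $w$ contributes at least $(v-0.0013)/(200(3+q))$. This bound is trivially true when $v\le0$ as well.

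Put $X=\tau_P-0.0013\,n_P-\alpha_P-\frac32q$, and note that $X\le2$. If $X\le0$, then (9) is trivial. Otherwise, sum over the non-end children and remove the conditioning:
$$\mathbb E\,U_P\ge\frac{1-q/2}{3+q}\cdot\frac X{200}\ge\frac{(1-5q/6)X}{600}\ge\frac{X-5q/3}{600}.$$
This is (9).

**Step 3: finding $T$.** Take $\zeta=10^{-9}$. Since $0\le\langle U\rangle\le\langle n\rangle\le1$, replacing $\mu$ by $\mu_\lambda$ raises the expectation of $c(T)-\frac12\langle U\rangle$ by at most $2\zeta$.

Each term of $U_P$ depends only on the four counts $|T\cap E(P)|$, $I_w$, $O_w$ and $N_P$. Their joint distribution under $\mu_\lambda$ can be computed in polynomial time by the matrix-tree theorem and interpolation in four variables. The same holds after fixing any edges in or out of $T$, by contraction and deletion. As in [KKO23], the method of conditional expectations finds a tree for which $c(T)-\frac12\langle U\rangle$ is at most its mean. Steps 1 and 2 complete the proof. ∎

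## 7. Proof of Theorem 1

Let $\varepsilon=10^{-6}$. The algorithm returns the cheapest of four tours: the tour from Lemma 3 applied to a minimum spanning tree with no requests, and the tours of Propositions A, B and C. Every construction is deterministic and takes polynomial time.

Suppose, for a contradiction, that all four tours cost more than $3/2-\varepsilon$.

The first tour costs at most $3/2-\Gamma$, so $\Gamma<\varepsilon$. By Lemma 6,
$$\langle\alpha\rangle,\ \langle\beta\rangle\le\frac{2\cdot10^{-6}}{\ln1.003}<0.000668 .$$

Proposition B gives $0.33\langle g\rangle<\varepsilon+\frac\xi2\langle\alpha\rangle\le2.002\cdot10^{-6}$. Hence $\langle g\rangle<6.1\cdot10^{-6}$, and
$$\langle12m+10g\rangle\le(12/\eta+10)\langle g\rangle<0.0082 .$$

Proposition C, together with $\langle n\rangle\le1$, gives
$$\langle\tau\rangle\le0.00251+\langle\alpha\rangle+\tfrac{19}6\langle\operatorname{ex}\rangle .$$

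Insert these bounds into Lemma 8, recalling that $\beta=\operatorname{ex}+2\ell$:
$$\begin{aligned}
\big\langle\Phi+\alpha+\tfrac\beta2\big\rangle
&\le0.027+0.01004+0.0082+10\langle\alpha\rangle+\tfrac{41}3\langle\operatorname{ex}\rangle+10\langle\ell\rangle+\tfrac12\langle\beta\rangle\\
&\le0.04524+10\langle\alpha\rangle+14.2\langle\beta\rangle\\
&<0.0615 .
\end{aligned}$$

The tour of Proposition A therefore costs at most
$$\frac{22+8.033\cdot0.0615}{15}<1.4997<\frac32-\varepsilon ,$$
a contradiction. ∎
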